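# Submodular minimisation on diamonds: a short proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kuivinen proved a min–max theorem, a good characterisation and a pseudo-polynomial algorithm for minimising submodular functions on products of diamonds. Fujishige, Király, Makino, Takazawa and Tanigawa later obtained a polynomial algorithm through generalised fractional matroid matchings. We derive these results from three elementary lemmas, which round a fractional point by a majority test in each coordinate and one sort. A further argument, not needed for diamonds, extends the algorithms to every finite lattice.

## 1. Introduction

A *diamond* is a lattice $L=\{\bot,\top\}\cup A$, where $A$ is a set of $k\ge3$ pairwise incomparable *atoms* between $\bot$ and $\top$. The product $L^n$ is ordered coordinatewise, and we also write $\bot,\top$ for its extreme elements. A function $f$ on a lattice is *submodular* if
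$$f(x\wedge y)+f(x\vee y)\le f(x)+f(y)\qquad\text{for all }x,y.$$

**Theorem 1.** *Let $L$ be a diamond with $k$ atoms, and let $f:L^n\to\mathbb Z$ be a submodular function given by a value oracle. Put $M=\max(2,\max|f|)$; this number need not be known.*

*(a) A minimiser of $f$ can be found with $O(n^3k^2M^2)$ oracle calls, in time polynomial in $n$, $k$ and $M$.*

*(b) The value $\min f$ has a certificate that can be verified in time polynomial in $n$, $k$ and $\log M$.*

*(c) A minimiser of $f$ can be found in time polynomial in $n$, $k$ and $\log M$.*

### Previous results

Kuivinen [9] proved pseudo-polynomial solvability, the good characterisation (b), and a min–max formula (Theorem 2 below). Fujishige and Tanigawa [6] generalised the min–max formula. The best previous algorithmic result is polynomial solvability, due to Fujishige, Király, Makino, Takazawa and Tanigawa [5].

Both earlier algorithms use the ellipsoid method to reduce minimisation to linear optimisation over a polyhedron $P(f)$. The greedy algorithm does not solve that optimisation problem, and solving it is the main work.

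- Kuivinen analyses chains of tight constraints and proves that $P(f)$ is half-integral. He then walks between vertices, using further runs of the ellipsoid method and submodular set function minimisation.
- Fujishige et al. develop an algorithm for a generalisation of weighted fractional matroid matching, extending an algorithm of Gijswijt and Pap.

### What is new

We show that this optimisation problem can be avoided. Given a probability distribution on each coordinate, we write down a chain in $L^n$ and a separable lower bound on $f$. The expected value of the lower bound is at least the smallest value of $f$ on the chain. Hence either the chain contains a minimiser, or the lower bound is a cutting plane.

Sections 2 and 3 contain the whole proof of Theorem 1. Part (a) is a projected gradient iteration, with no ellipsoid method. Part (b) uses basic linear programming, and part (c) uses the standard ellipsoid theorem. We need no vertex structure, half-integrality, matroid matching or algorithm for submodular set functions. Section 4 derives Kuivinen's min–max formula from the first lemma.

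Section 5 extends the algorithms to all finite lattices. To our knowledge this is a new result. It answers a question of Cohen, Cooper, Jeavons and Krokhin [2], restated in [9].

The method adapts Edmonds' greedy vectors [3] and the sorting argument behind the Lovász extension [11]. One distribution per coordinate is also used in the basic LP relaxation of valued constraint problems [13], and by Bach [1] for products of chains. The iteration in (a) is the classical relaxation method for linear inequalities [12].

## 2. Three lemmas

Subtracting a constant, which at most doubles $M$, we assume throughout that $f(\bot)=0$. In this section $f$ may be real-valued.

Write $x[i\leftarrow u]$ for $x$ with its $i$th coordinate replaced by $u$. For $x\le x'$ in $L^n$ and $a\le b$ in $L$, submodularity applied to $x[i\leftarrow b]$ and $x'[i\leftarrow a]$ gives
$$f(x[i\leftarrow b])-f(x[i\leftarrow a])\ \ge\ f(x'[i\leftarrow b])-f(x'[i\leftarrow a]).\tag{1}$$

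Let $Q\subseteq\mathbb R^{[n]\times L}$ be the polytope of all $\mu$ such that each block $\mu(i,\cdot)$ is a probability distribution on $L$. Each $y\in L^n$ gives a $0/1$ vertex $e_y$ of $Q$, with $\langle w,e_y\rangle=\sum_i w(i,y_i)$.

A *path* $C$ is a chain $\bot=t_0<t_1<\dots<t_m=\top$ in $L^n$ in which step $j$ changes a single coordinate $i_j$, from $a_j$ to $b_j$. A step may take a coordinate directly from $\bot$ to $\top$. Put
$$g_j(u)=f(t_j[i_j\leftarrow u])\qquad(u\in L).$$
Then $g_j$ is submodular on $L$, with $g_j(a_j)=f(t_{j-1})$ and $g_j(b_j)=f(t_j)$. The *greedy vector* of $C$ is
$$w_C(i,u)=\sum_{j:\ i_j=i}\bigl(g_j(u\wedge b_j)-g_j(u\wedge a_j)\bigr).\tag{2}$$
Since $m\le 2n$, it can be computed with at most $2n|L|$ oracle calls.

**Lemma 1 (lower bound).** *For every path $C$ and every $y\in L^n$, we have $\langle w_C,e_y\rangle\le f(y)$.*

*Proof.* Fix $j$ and put $i=i_j$. Applying (1) to $y\wedge t_j\le t_j$ and $y_i\wedge a_j\le y_i\wedge b_j$ gives
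$$f(y\wedge t_j)-f(y\wedge t_{j-1})\ \ge\ g_j(y_i\wedge b_j)-g_j(y_i\wedge a_j).$$
Sum over $j$. The left side telescopes to $f(y)$. ∎

The next lemma concerns a single coordinate. Let $\nu$ be a probability distribution on $L$. For $a<b$ in $L$ and a *label* $\theta\in[0,1]$, write $a\xrightarrow{\theta}b$ if every submodular $g:L\to\mathbb R$ satisfies
$$\sum_{u\in L}\nu(u)\bigl(g(u\wedge b)-g(u\wedge a)\bigr)\ \ge\ \theta\,\bigl(g(b)-g(a)\bigr).\tag{3}$$
A *schedule* for $\nu$ is a sequence of such steps leading from $\bot$ to $\top$, with nonincreasing labels.

**Lemma 2 (majority test).** *Let $s=\sum_{a\in A}\nu(a)$. If some atom $p$ has $\nu(p)>s/2$, then*
$$\bot\xrightarrow{\ \nu(\top)+\nu(p)\ }p\xrightarrow{\ \nu(\top)+s-\nu(p)\ }\top$$
*is a schedule for $\nu$. Otherwise $\bot\xrightarrow{\ \nu(\top)+s/2\ }\top$ is a schedule for $\nu$.*

*Proof.* The labels lie in $[0,1]$ and are nonincreasing. To check (3), we may assume $g(\bot)=0$. Then $g(a)+g(a')\ge g(\top)$ for distinct atoms $a,a'$.

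In the first case, the left side of (3) for $\bot\to p$ equals $(\nu(\top)+\nu(p))\,g(p)$, as required. For $p\to\top$ it equals
$$\nu(\top)\bigl(g(\top)-g(p)\bigr)+\sum_{a\in A\setminus\{p\}}\nu(a)\,g(a),$$
and each $g(a)$ in this sum is at least $g(\top)-g(p)$.

In the second case, put $\gamma(a)=g(a)-g(\top)/2$. Then (3) says that $\sum_{a\in A}\nu(a)\gamma(a)\ge0$. This is clear unless $\gamma(q)<0$ for some atom $q$. In that event $\gamma(a)\ge|\gamma(q)|$ for every other atom $a$, so the sum is at least $|\gamma(q)|\,(s-2\nu(q))\ge0$. ∎

Given $\mu\in Q$, take this schedule for each block $\mu(i,\cdot)$. Sort all their steps by nonincreasing label, keeping the order within each schedule. Performing the steps in this order gives a path $C(\mu)$.

**Lemma 3 (rounding).** *For $\mu\in Q$ and $C=C(\mu)$, we have $\min_{t\in C}f(t)\le\langle w_C,\mu\rangle$.*

*Proof.* Let $\theta_1\ge\dots\ge\theta_m$ be the sorted labels, and put $\theta_0=1$ and $\theta_{m+1}=0$. Applying (3) to each $g_j$, and using $f(t_0)=0$, we get
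$$\langle w_C,\mu\rangle\ \ge\ \sum_{j=1}^m\theta_j\bigl(f(t_j)-f(t_{j-1})\bigr)\ =\ \sum_{j=0}^m(\theta_j-\theta_{j+1})\,f(t_j).$$
The right side is a convex combination of values of $f$ on $C$. ∎

## 3. Proof of Theorem 1

We first compute a bound on all greedy vectors. Let $B\le M$ be the maximum of $1$ and the $2n|L|$ numbers $|f(\bot[i\leftarrow u])|$ and $|f(\top[i\leftarrow u])|$. By (1), each summand in (2) lies between the corresponding differences at $\top$ and at $\bot$, so its absolute value is at most $2B$. There are at most two summands. Hence every greedy vector is integral, with entries of absolute value at most $D:=4B$.

### (a) The pseudo-polynomial algorithm

Put $G=n|L|D^2$, so that $\|w_C\|^2\le G$ for every path $C$. Let $\Pi$ be the Euclidean projection onto $Q$.

> Start with $\mu=e_\bot$. Repeat $2nG+1$ times: compute $C=C(\mu)$ and replace $\mu$ by $\Pi(\mu-w_C/G)$. Output the best point on any of the paths computed.

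Let $y$ be a minimiser. If $C=C(\mu)$ contains no minimiser, then Lemmas 1 and 3 and the integrality of $f$ give
$$\langle w_C,\mu-e_y\rangle\ \ge\ \min_{t\in C}f(t)-f(y)\ \ge\ 1.\tag{4}$$
Projection onto $Q$ does not increase the distance to $e_y\in Q$. So the next iterate $\mu'$ satisfies
$$\|\mu'-e_y\|^2\ \le\ \|\mu-e_y\|^2-\frac2G+\frac{\|w_C\|^2}{G^2}\ \le\ \|\mu-e_y\|^2-\frac1G.$$
Initially $\|\mu-e_y\|^2\le2n$, so this cannot happen in all $2nG+1$ rounds. The output is therefore a minimiser. The number of oracle calls is $O(nG\cdot n|L|)=O(n^3k^2M^2)$.

The arithmetic can be done exactly. On each block, $\Pi$ acts by $v_u\mapsto\max(v_u-\rho,0)$, where $\rho$ makes the entries sum to $1$. Thus $\rho=(S_r-1)/r$ for some $r\le|L|$, where $S_r$ is the sum of the $r$ largest entries. After $R$ rounds each block has a common denominator of at most $G|L|^R$. All bit lengths are therefore polynomial in $n$, $k$ and $M$. ∎

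### (b) The certificate

Let $W$ be the convex hull of the greedy vectors. By Lemma 3, $\max_{w\in W}\langle w,\mu\rangle\ge\min f$ for every $\mu\in Q$. By Lemma 1, equality holds at $\mu=e_y$ when $y$ is a minimiser. The minimax theorem now gives
$$\min f=\min_{\mu\in Q}\max_{w\in W}\langle w,\mu\rangle=\max_{w\in W}\ \sum_{i=1}^n\min_{u\in L}w(i,u).\tag{5}$$
The right side is the value of the linear program
$$\max\Bigl\{\sum_i\eta_i\ :\ \eta_i\le\sum_C\lambda_Cw_C(i,u)\ \text{ for all }i,u;\quad \sum_C\lambda_C=1;\quad\lambda\ge0\Bigr\}.$$
It has $n|L|+1$ constraints besides $\lambda\ge0$. So a basic optimal solution has at most $n|L|+1$ nonzero weights $\lambda_C$. By Cramer's rule, their bit lengths are polynomial in $n$, $k$ and $\log M$.

The certificate consists of these paths, their weights, and a minimiser $y$. The verifier checks that the weights form a probability distribution, computes $w=\sum_C\lambda_Cw_C$ using the oracle, and checks that $f(y)=\sum_i\min_u w(i,u)$. By Lemma 1, acceptance implies $f(y)=\min f$. ∎

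### (c) The polynomial algorithm

We use the following standard result.

**Ellipsoid theorem** [7, Theorem 6.4.9]. *Let $K\subseteq\mathbb R^d$ be a polyhedron defined by rational inequalities, each of encoding length at most $\varphi$. Given $d$, $\varphi$ and a strong separation oracle for $K$, one can find a point of $K$ or determine that $K$ is empty, in oracle-polynomial time in $d+\varphi$.*

By Lemma 1, $-nD\le\min f\le0$. By binary search, it suffices to solve the following problem for an integer $\tau$ in this range: find $t$ with $f(t)\le\tau$, or determine that none exists. Run the ellipsoid method on
$$K_\tau=\{\mu\in Q:\ \langle w_C,\mu\rangle\le\tau\text{ for all paths }C\},$$
whose inequalities have encoding length $O(n|L|\log(nD))$. Answer a query $\mu$ as follows.

1. If $\mu\notin Q$, return a violated constraint of $Q$.
2. Otherwise compute $C=C(\mu)$. If some $t\in C$ has $f(t)\le\tau$, stop the run and output $t$.
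3. Otherwise $\langle w_C,\mu\rangle>\tau$ by Lemma 3. Return this violated constraint.

Every answer returned is valid, so the run ends in polynomial time. If it is not stopped in step 2, there are two possibilities. It may find $\mu\in K_\tau$, and then $C(\mu)$ contains a suitable $t$ by Lemma 3. Or it may report that $K_\tau$ is empty. Then no suitable $t$ exists, because $f(t)\le\tau$ implies $e_t\in K_\tau$ by Lemma 1. ∎

This completes the proof of Theorem 1.

## 4. Kuivinen's min–max formula

Equation (5) is already a min–max formula. For completeness we also derive Kuivinen's. We follow his plan, with Lemma 1 replacing his inductive analysis of the greedy algorithm.

For $z\in\mathbb R^{[n]\times A}$, put
$$z(i,\bot)=0,\qquad z(i,\top)=\max_{a\ne a'\in A}\bigl(z(i,a)+z(i,a')\bigr),\qquad z(y)=\sum_i z(i,y_i).$$
Let $P(f)=\{z: z(y)\le f(y)\text{ for all }y\in L^n\}$. Call $z$ *unified* if, for each $i$, the entries $z(i,a)$ with $a\in A$ are all equal apart from one largest entry. Write $z^-$ for the entrywise minimum of $z\in\mathbb R^{[n]\times A}$ and $0$.

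**Theorem 2** [9, Theorems 4.3 and 4.5]. *If $f:L^n\to\mathbb R$ is submodular and $f(\bot)=0$, then*
$$\begin{aligned}\min f&=\max\{z(\top):\ z\in P(f),\ z\le0,\ z\text{ unified}\}\\&=\max\{x^-(\top):\ x\in P(f),\ x(\top)=f(\top),\ x^-\text{ unified}\}.\end{aligned}$$
*If $f$ is integer-valued, the first maximum is attained by an integer vector.*

*Proof.* If $z\in P(f)$ is unified and nonpositive, then $z(\top)\le z(y)\le f(y)$ for all $y$. Also, $x\in P(f)$ implies $x^-\in P(f)$. So both maxima are at most $\min f$.

Put $h(y)=\min_{v\le y}f(v)$. This function is submodular: apply the submodularity of $f$ to points attaining $h(y)$ and $h(y')$. It is nonincreasing, with $h\le f$, $h(\bot)=0$ and $h(\top)=\min f$. Let $w$ be the greedy vector of $h$ for the path whose $i$th step raises coordinate $i$ from $\bot$ to $\top$. Each $w(i,\cdot)$ is submodular, nonpositive and zero at $\bot$, and $\sum_iw(i,\top)=\min f$.

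For each $i$, choose an atom $p$ maximising $w(i,p)$. Set $z(i,p)=w(i,p)$, and set $z(i,a)=w(i,\top)-w(i,p)$ for atoms $a\ne p$. For these atoms, submodularity gives
$$z(i,a)\le w(i,a)\le w(i,p)\le0.$$
So $z$ is unified and nonpositive, and $z(i,\top)=w(i,\top)$. Hence $z(\top)=\min f$, and Lemma 1 gives $z(y)\le\langle w,e_y\rangle\le h(y)\le f(y)$. If $f$ is integral, so is $z$. This proves the first formula.

For the second, the unified vectors $x\in P(f)$ with $x\ge z$ form a nonempty compact set. Choose one with the largest sum of entries. The function $y\mapsto f(y)-x(y)$ is nonnegative and submodular, and it vanishes at $\bot$. Its zeros are therefore closed under joins, so there is a largest zero $T$.

Suppose $T_i\ne\top$, and take an atom $q\ge T_i$. If an atom $p\ne q$ maximises $x(i,\cdot)$ on $A$, increase $x(i,p)$ slightly. Otherwise increase all $x(i,a)$ with $a\ne q$ by the same small amount. The vector stays unified. It also stays in $P(f)$, because $x(y)$ is unchanged for $y\le T$ and all other constraints are slack. This contradicts the choice of $x$.

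Thus $T=\top$, that is, $x(\top)=f(\top)$. Finally, $x^-$ is unified and $x^-\ge z$, so $x^-(\top)\ge\min f$. ∎

## 5. Extension to every finite lattice

Nothing above depends on this section. Besides diamonds, polynomial oracle algorithms were known for distributive lattices and for lattices built from tractable ones by the constructions of Krokhin and Larose [10]. Thapper and Živný [13] handle every finite lattice when $f$ is an explicit sum of terms of bounded arity.

**Theorem 3.** *Let $L$ be any finite lattice, given by its meet and join tables. A submodular function $f:L^n\to\mathbb Z$ given by a value oracle can be minimised in time polynomial in $n$, $|L|$ and $\log M$. The numbers of oracle calls and arithmetic operations can be made polynomial in $n$ and $|L|$ alone.*

Sections 2 and 3 used the diamond only in Lemma 2 and in bounding the number of steps per coordinate by two. In general there are fewer than $|L|$ such steps, so we may take $D=2|L|B$. It remains to replace Lemma 2. Schedules resemble Harder–Narasimhan filtrations, with labels as slopes. The existence proof below is modelled on the vanishing-discount argument for nonexpansive maps (compare [8]).

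**Lemma 4.** *Every probability distribution $\nu$ on a finite lattice $L$ has a schedule. For rational $\nu$, one can be computed in time polynomial in $|L|$ and the encoding length of $\nu$.*

*Proof.* **A fixed point.** Fix $\varepsilon>0$. For $u\in L$ and a nonincreasing map $\psi:\mathbb R\to L$, define
$$(U_u\psi)(s)=\psi(s)\vee\bigl(u\wedge\psi(s-\varepsilon\nu(u))\bigr).$$
The map $U_u\psi$ is nonincreasing, depends monotonically on $\psi$, and satisfies $\psi(s)\le(U_u\psi)(s)\le\psi(s-\varepsilon\nu(u))$. Let $U$ be the composition of all the $U_u$ in a fixed order. Every map $\psi'$ arising on the way from $\psi$ to $U\psi$, including these two, satisfies
$$\psi(s)\le\psi'(s)\le\psi(s-\varepsilon).\tag{6}$$

The nonincreasing maps that equal $\top$ for $s<0$ and $\bot$ for $s>1$ form a complete lattice under the pointwise order. By (6), the operator sending $\psi$ to $s\mapsto(U\psi)((1+\varepsilon)s)$ maps this lattice into itself. By the Knaster–Tarski theorem, a monotone self-map of a complete lattice has a fixed point. So there is such a $\psi$ with
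$$(U\psi)((1+\varepsilon)s)=\psi(s)\qquad\text{for all }s.\tag{7}$$
The values of $\psi$ form a chain $\bot=c_0<\dots<c_r=\top$. Its breakpoints $\sigma_l=\sup\{s:\psi(s)\ge c_l\}$ satisfy $1\ge\sigma_1\ge\dots\ge\sigma_r\ge0$.

**The limit.** Let $\varepsilon\to0$ along a sequence on which the chain is constant and every $\sigma_l$ converges. Group the indices $l\ge1$ by their limits. Each group is an interval $J=\{l_0+1,\dots,l_1\}$. Let $\theta$ be its limit, and put $a=c_{l_0}$ and $b=c_{l_1}$. We show that $a\xrightarrow{\theta}b$. These steps, one for each group, then form a schedule.

Choose $\alpha<\theta<\beta$ so that $[\alpha,\beta]$ contains no other limit. For small $\varepsilon$, the map $\psi$ equals $b$ on $[\alpha-2\varepsilon,\alpha]$ and $a$ on $[\beta-2\varepsilon,\beta]$. By (6), each intermediate map $\psi'$ equals $b$ on $[\alpha-\varepsilon,\alpha]$ and $a$ on $[\beta-\varepsilon,\beta]$.

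Let $g$ be submodular. Consider the stage at which $U_u$ is applied to $\psi'$, and put $\delta=\varepsilon\nu(u)$. Submodularity applied to $\psi'(s)$ and $u\wedge\psi'(s-\delta)$ gives
$$g\bigl((U_u\psi')(s)\bigr)-g\bigl(\psi'(s)\bigr)\ \le\ g\bigl(u\wedge\psi'(s-\delta)\bigr)-g\bigl(u\wedge\psi'(s)\bigr).$$
Integrate over $[\alpha,\beta]$. On the right only the end intervals $[\alpha-\delta,\alpha]$ and $[\beta-\delta,\beta]$ survive, leaving $\delta\,(g(u\wedge b)-g(u\wedge a))$. Summing over the stages gives
$$\int_\alpha^\beta\bigl(g((U\psi)(s))-g(\psi(s))\bigr)\,ds\ \le\ \varepsilon\sum_u\nu(u)\bigl(g(u\wedge b)-g(u\wedge a)\bigr).$$
By (7), $U\psi$ is $\psi$ with each breakpoint $\sigma_l$ moved to $(1+\varepsilon)\sigma_l$. So for small $\varepsilon$ the left side equals $\varepsilon\sum_{l\in J}\sigma_l\,(g(c_l)-g(c_{l-1}))$. Dividing by $\varepsilon$ and passing to the limit gives (3).

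**Computation.** By Farkas' lemma, (3) holds for all submodular $g$ exactly when it is a nonnegative combination of the $|L|^2$ submodular inequalities on $L$. This is a linear system in $\theta$ and the multipliers. So $I(a,b)=\{\theta\in[0,1]:a\xrightarrow{\theta}b\}$ is empty or a closed interval, and two linear programs determine it.

Put $\Theta(\bot)=1$. Going upwards through $L$, let $\Theta(b)$ be the largest element of $\bigcup_{a<b}\bigl(I(a,b)\cap[0,\Theta(a)]\bigr)$, or $-\infty$ if this set is empty. By induction, $\Theta(b)$ is the largest possible last label of a sequence of steps from $\bot$ to $b$ with nonincreasing labels. Since a schedule exists, tracing back from $\top$ finds one. ∎

*Proof of Theorem 3.* With Lemma 4 in place of Lemma 2, the proof of Theorem 1(c) gives the first assertion.

For the second we use the algorithm of Frank and Tardos [4]. Given $w\in\mathbb Q^d$ and $N\in\mathbb N$, it finds an integer vector $\tilde w$ such that $\langle\tilde w,v\rangle$ and $\langle w,v\rangle$ have the same sign for all integer vectors $v$ with $\|v\|_1<N$. It runs in polynomial time. Both its number of arithmetic operations and the encoding length of $\tilde w$ are polynomial in $d$ and $\log N$.

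Let $d=n|L|$, and fix an unknown minimiser $y$. Run the ellipsoid method for the one-point polytope $K=\{e_y\}$, for which $\varphi=O(d)$. Answer queries outside $Q$ as before. For a query $\mu\in Q$ with common denominator $q$, compute $C=C(\mu)$ and return $\tilde w_C$, taking $N=2nq+1$.

As long as no path has contained a minimiser, (4) and the choice $v=q(\mu-e_y)$ give $\langle\tilde w_C,\mu\rangle>\langle\tilde w_C,e_y\rangle$. The answers are then valid, and their lengths are polynomial in $d$ and the query length. So within a number of steps polynomial in $d$, either some path contains a minimiser or the method returns $e_y$. Stop the run at that bound, and output the best point of $L^n$ seen on a path or returned by the method. ∎
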